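\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,enumitem,fullpage,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{alphtheorem}{Theorem}
\renewcommand{\thealphtheorem}{\Alph{alphtheorem}}
\newtheorem{alphcorollary}[alphtheorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\setlist[enumerate]{label=(\roman*)}

\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\Ut}{\widetilde{U}}

\title{The theorem of de Franchis--Severi for abelian towers}
\author{Claude}
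\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the abelian covers of a complex curve with a fixed branch locus dominate only finitely many curves of any given genus $g\geq 2$, and that all the maps involved factor through a single cover.
For the tower of Fermat curves, this finiteness is due to Baker, Gonz\'alez-Jim\'enez, Gonz\'alez and Poonen, who asked about other families of curves.
We extend the result to abelian covers of varieties of any dimension, and we show that it fails for metabelian covers.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

By classical theorems of de Franchis and Severi, the function field of a complex curve has only finitely many subfields of genus at least two; see \cite{Kani} for a proof and for the history.
An infinite tower of curves can of course dominate infinitely many curves, but one may hope that finiteness persists once the genus of the target is fixed.
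This problem was raised by Baker, Gonz\'alez-Jim\'enez, Gonz\'alez and Poonen \cite{BGGP}.
They conjectured such a statement for the modular curves $X_1(N)$, proved it for the Fermat curves, and asked whether it holds for other families.
In this paper we prove it for the abelian covers of an arbitrary curve with an arbitrary fixed branch locus.
\smallbreak

Over the complex numbers, the result on Fermat curves reads as follows \cite[Theorem~9.1]{BGGP}.

\begin{theorem*}[Baker--Gonz\'alez-Jim\'enez--Gonz\'alez--Poonen]
For each $g\geq 2$, only finitely many curves of genus $g$ are dominated by a Fermat curve $x^n+y^n=z^n$ for some $n\geq1$.
\end{theorem*}

The Fermat curves are cofinal among the abelian covers of $\mathbb{P}^1$ branched over three points.
Their Jacobians have complex multiplication, and the proof in \cite{BGGP} rests on Aoki's determination of the simple factors of these Jacobians \cite{Aoki}.
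This input is specific to three branch points on the line.
\smallbreak

To state our result, let $X$ be a smooth projective complex curve with function field $K$, and let $S\subset X$ be a finite set, possibly empty.
We write $K_S^{\mathrm{ab}}$ for the maximal abelian extension of $K$ which is unramified outside $S$.
A \emph{subfield of genus $g$} is a subfield which is isomorphic, as a $\CC$-algebra, to the function field of a smooth projective curve of genus $g$.
Such a subfield is not required to contain $K$.

\begin{alphtheorem}\label{thm:main}
For every $g\geq 2$, the field $K_S^{\mathrm{ab}}$ has only finitely many subfields of genus $g$.
\end{alphtheorem}

Thus the abelian covers of $X$ which are unramified outside $S$ dominate only finitely many curves of genus $g$, and one finite cover accounts for all the maps to these curves.
For $S=\emptyset$, the theorem concerns the pullbacks of $X$ along the multiplication maps of its Jacobian.
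For $X=\mathbb{P}^1$, it gives the following statement on the generalized Fermat curves of \cite{GHL}, whose case $r=1$ is the theorem quoted above.

\begin{alphcorollary}\label{cor:fermat}
Let $t_1,\ldots,t_r$ be distinct nonzero complex numbers and let $g\geq2$.
Then only finitely many curves of genus $g$ are dominated, for some $n\geq 1$, by the curve in $\mathbb{P}^{r+1}$ with equations
\[ x_{i+1}^n=x_0^n-t_ix_1^n \qquad (i=1,\ldots,r). \]
\end{alphcorollary}

By restricting to curves, we also obtain a version in any dimension.

\begin{alphcorollary}\label{cor:higher}
Let $U$ be a smooth quasi-projective complex variety and let $g\geq 2$.
Then the compositum of the function fields of the finite abelian \'etale covers of $U$ has only finitely many subfields of genus $g$.
\end{alphcorollary}

Theorem~\ref{thm:main} is related to the study of Mordell--Weil groups in towers of function fields; see for instance \cite{Ellenberg}.
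The closest work we know of is the recent preprint \cite{MW}.
It shows, under a condition on the trace, that all points of an abelian variety over $K_S^{\mathrm{ab}}$ are defined at a finite level.
Results of this kind, applied to the Jacobian of a given curve $Y$, control the maps to $Y$, which is the de Franchis half of the problem.
The new content of Theorem~\ref{thm:main} is the Severi half, in which $Y$ ranges over the whole moduli space.
Our proof treats both halves together and makes no use of the Jacobian of $Y$.
\smallbreak

The proof has two parts.
Let $f$ be a nonconstant map from an abelian cover with group $G$ to a curve of genus $g$.
In Section~\ref{sec:degree} we extend the cover to the symmetric square of $X$ and deduce from Bogomolov's instability theorem that $\deg f\geq |G|/(4(2g+1)^2)$.
In other words, the hyperbolic area swept out by $f$ has positive density.
In Sections~\ref{sec:barrier} and~\ref{sec:rigidity} we prove a rigidity theorem: two maps whose area has positive density, and which are close on a fixed compact subset of the maximal abelian cover, are equal.
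Here we use that the logarithm of the distance between two maps is essentially a subharmonic function whose Laplacian dominates their area.
The pigeonhole principle, applied to the translates of $f$, then bounds the index of the stabilizer of $f$ in $G$.
\smallbreak

In Section~\ref{sec:metabelian} we show that ``abelian'' cannot be weakened to ``metabelian'' in Theorem~\ref{thm:main}, even for $S=\emptyset$.

\subsection{Conventions}
We work over $\CC$, and varieties and covers are connected.
We fix $X$, $S$ and $g\geq 2$, and we put $U=X\setminus S$.
Enlarging $S$ only strengthens Theorem~\ref{thm:main}, so we assume that $S=\{p_1,\ldots,p_s\}$ with $s\geq3$.
The letter $Y$ denotes a smooth projective curve of genus $g$.
The curves $U$ and $Y$ and their covering spaces carry the complete metrics of curvature $-1$, with area form $dA$ and Laplacian $\Delta$.
By the Schwarz lemma, holomorphic maps between them satisfy $|df|\leq 1$.

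The letters $c$ and $C$ denote positive constants which may change from line to line.
They depend only on $U$, $g$ and auxiliary choices made in terms of these; in particular, they never depend on $Y$, on a cover, on a map, or on the parameter $T$ introduced below.
We write $t_+=\max(t,0)$, and we put
\[ A=\operatorname{area}(U), \qquad \alpha=\frac{\pi(g-1)}{3(2g+1)^2}. \]

\section{Preliminaries}

\subsection{The maximal abelian cover}

Let $q$ be the genus of $X$, let $\Lambda=\mathrm{H}_1(U,\ZZ)$, and let $\Ut\to U$ be the covering with group $\Lambda$.
We choose a basis $\tau_1,\ldots,\tau_k$ of $\Lambda$, where $k=2q+s-1$, such that $\tau_j$ is a small loop around $p_j$ for $j<s$.
We let $|\cdot|$ be the corresponding Euclidean norm.
A finite quotient $G$ of $\Lambda$ defines a cover $U_G\to U$, with smooth compactification $X_G$.
We view a morphism $X_G\to Y$ also as a holomorphic map $\Ut\to Y$.

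Choose disjoint horocyclic neighborhoods of the cusps of $U$, and a closed coordinate disc $V=\{|z|\leq1\}$ disjoint from their closures, such that the total area of all these sets is less than $\alpha$.
Put $F=\{|z|\leq 1/3\}\subset V$.
The complement of the cusp neighborhoods is a compact surface with boundary.
We cut it into a polygon along $2q$ loops based at an interior point and one arc from this point to each boundary circle, all of them avoiding $V$.
Let $P\subset\Ut$ be a closed lift of this polygon, and regard $F$ and $V$ as subsets of $P$.
We write $P_\lambda$, $V_\lambda$, $F_\lambda$ for the translates by $\lambda\in\Lambda$, and we call the $P_\lambda$ \emph{tiles}.

The loop $\tau$ around a cusp has infinite order in $\Lambda$.
Hence each component of the complement of the tiles is a horoball $\{\im t>h\}$, on which such a $\tau$ acts by $t\mapsto t+1$.
The tiles adjacent to this horoball are indexed by one coset of $\ZZ\tau$, and they meet its boundary in consecutive unit intervals.

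Finally, choose a connected, relatively compact open set $N\subset\Ut$ which contains $P$ and all $P_{\pm\tau_j}$, and whose boundary meets no $V_\lambda$.
Let $\Sigma\subset\Lambda$ be a finite set containing $0$ such that $N$ is covered by the tiles indexed by $\Sigma$ and the horoballs adjacent to them.

\subsection{Harmonic coordinates}

Let $x\colon\Ut\to\RR^{2q}$ be obtained by integrating a basis of the real harmonic $1$-forms on $X$.
For $j<s$, let $\eta_j$ be the differential of the third kind with poles at $p_j$ and $p_s$ which has real periods and satisfies $\int_{\tau_j}\eta_j=1$.
Integrating these forms gives a holomorphic map
\[ \zeta=y+i\beta\colon\Ut\to\CC^{s-1}. \]
The function $\beta$ is $\Lambda$-invariant.
An element $\lambda\in\Lambda$ translates $x$ and $y$ by vectors which we denote by $x(\lambda)$ and $y(\lambda)$.
For $j<s$, we have $x(\tau_j)=0$, and $y(\tau_j)$ is the $j$-th unit vector.
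Thus $\lambda\mapsto(x(\lambda),y(\lambda))$ identifies $\Lambda$ with a lattice in $\RR^k$.

On a horoball with stabilizer $\ZZ\tau$, the function $\zeta-t\,y(\tau)$ has bounded oscillation, and $y(\tau)\neq0$.
Choose a smooth function $\psi\geq 0$ on $U$ which equals $|y(\tau)|\im t$ in each cusp neighborhood.
Then
\begin{equation}\label{eq:bounded}
|\beta|-\psi,\qquad \Delta\psi,\qquad \Delta|x|^2=2|dx|^2 \qquad\text{are bounded on }\Ut.
\end{equation}

\subsection{Discretizing Brownian motion}\label{sec:walk}

We use the construction of Lyons and Sullivan \cite{LS}.
Let $(\omega_t)$ be the Brownian motion on $\Ut$ with generator $\Delta$, started from the uniform measure on the circle $\partial V_\lambda$.
Wait until it hits some $F_\mu$, and then until it reaches $\partial V_\mu$.
Given the entry point in $F_\mu$, the exit point has a density $\mathfrak{p}\geq 1/2$ with respect to the uniform measure, by Poisson's formula.
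We stop at the exit point with probability $1/(2\mathfrak{p})$, and otherwise we repeat the procedure.
Each attempt succeeds with probability $1/2$.
Given success and the path up to the entry point, the exit point is uniformly distributed on $\partial V_\mu$.

Let $\sigma$ be the time at which we stop, and let $\nu$ be the law of $\mu-\lambda$, where $\mu$ is the final index.
Since $U$ is complete of finite area, its Brownian motion is positive recurrent.
Hence the expected duration of an attempt is bounded, and $\EE\sigma<\infty$.
Iterating the construction gives a random walk $(Z_i)$ on $\Lambda$ with step distribution $\nu$.

Let $\Omega\subseteq\Ut$ be an open set whose boundary meets no $V_\mu$, and let $\sigma_\Omega$ be the exit time from $\Omega$.
For $V_\lambda\subset\Omega$, let $Q(\lambda,\mu)$ be the probability that $\sigma<\sigma_\Omega$ and that the final index is $\mu$.
Conditionally on this event, $\omega_\sigma$ is again uniformly distributed on $\partial V_\mu$.
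We write $QW(\lambda)=\sum_\mu Q(\lambda,\mu)W(\mu)$.
For $\Omega=\Ut$ we have $Q(\lambda,\mu)=\nu(\mu-\lambda)$.

\begin{lemma}\label{lem:steps}
Assume that $N_\lambda\subset\Omega$.
Then the following hold, with constants independent of $\Omega$.
\begin{enumerate}
\item We have $Q(\lambda,\lambda+\tau)\geq c$ for $\tau\in\{0,\pm\tau_1,\ldots,\pm\tau_k\}$.
\item For every measurable $h\geq0$, we have $\EE\int_0^{\min(\sigma,\sigma_\Omega)}h(\omega_t)\,dt\geq c\int_{P_\lambda\setminus V_\lambda}h\,dA$.
\item Let $\mu=\lambda+m\tau_j$ with $j<s$ and $m\neq0$, and let $H$ be the horoball over $p_j$ adjacent to $P_\lambda$.
Assume that $\Omega$ contains $N_\mu$ and the open half-disc in $H$ of Euclidean radius $3|m|$ centered at the midpoint of $P_\lambda\cap\partial H$.
Then $Q(\lambda,\mu)\geq c/m^2$.
\end{enumerate}
\end{lemma}
\begin{proof}
The open set $N_\lambda\setminus\bigcup_\mu F_\mu$ is connected.
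Hence the motion killed upon leaving it hits each $F_{\lambda+\tau}$ with positive probability, and its occupation density is bounded below on $P_\lambda\setminus V_\lambda$.
By $\Lambda$-invariance, this gives (i) and (ii).

Likewise, with probability at least $c$ the motion reaches a fixed small disc in $H\cap N_\lambda$ above the midpoint of $P_\lambda\cap\partial H$.
By the formula for the Poisson kernel of a half-disc, it then leaves the half-disc through the interval $P_\mu\cap\partial H$ with probability at least $c/m^2$.
From there it stops at $\mu$ without leaving $N_\mu$ with probability at least $c$.
This proves (iii).
\end{proof}

\begin{lemma}\label{lem:variation}
For $i\geq1$, the total variation distance between $\nu^{*i}$ and its translate by $m\tau_j$ is at most $C|m|/\sqrt{i}$.
If $j<s$, it is at most $C\sqrt{|m|/i}$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:steps}(i), each step of the walk is, with a fixed positive probability, a fair choice between $0$ and $\tau_j$.
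If there are $\ell$ such steps, their sum is binomial, and translation by $m\tau_j$ changes its law by at most $C|m|/\sqrt{\ell+1}$.
Averaging over $\ell$ gives the first bound.

Let $j<s$ and $m\neq0$, and let $R\geq1$ be an integer.
By Lemma~\ref{lem:steps}(iii), each step is, with probability $c/R$, uniformly distributed on $\{R\tau_j,\ldots,(2R-1)\tau_j\}$.
The probability that no such step occurs is at most $CR/i$.
Hence the distance is at most $C(R/i+|m|/R)$, and we take $R=\lceil\sqrt{|m|i}\,\rceil$.
\end{proof}

\section{Bounds on the degree}\label{sec:degree}

In this section we prove that the degree of a map $X_G\to Y$ is at least proportional to $|G|$.
We start with an extension result for rational functions of small degree.
Statements of this type are due to Serrano \cite{Serrano}, and the argument below is the standard one based on Reider's method \cite{Reider}; see also \cite{Lazarsfeld}.

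We recall Bogomolov's instability theorem \cite{Bogomolov, Lazarsfeld}.
If $\mathcal{E}$ is a vector bundle of rank two on a smooth projective surface with $c_1(\mathcal{E})^2>4c_2(\mathcal{E})$, then there is an exact sequence
\[ 0\to\mathcal{O}(L_1)\to\mathcal{E}\to\mathcal{O}(L_2)\otimes\mathcal{I}\to0, \]
where $\mathcal{I}$ is the ideal of a finite subscheme, and where $L_1-L_2$ has positive square and positive intersection with every ample divisor.

\begin{lemma}\label{lem:extension}
Let $\Gamma$ be a smooth irreducible curve on a smooth projective surface $Z$.
Let $h$ be a nonconstant rational function of degree $e$ on $\Gamma$, and assume that $\Gamma^2>4e$.
Then there are a divisor $D$ on $Z$ with $D\cdot\Gamma\leq2e$ and sections $u,u'$ of $\mathcal{O}(D)$ such that $u|_\Gamma\neq0$ and $h=(u'/u)|_\Gamma$.
\end{lemma}
\begin{proof}
Let $\mathcal{E}$ be the kernel of the surjection $\mathcal{O}_Z^{\oplus2}\to h^*\mathcal{O}_{\mathbb{P}^1}(1)$ defined by $h$.
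It is locally free, with $c_1(\mathcal{E})=-\Gamma$ and $c_2(\mathcal{E})=e$.
Apply Bogomolov's theorem and write $L_1=-D$, so that $L_2=D-\Gamma$.
Comparing second Chern classes, and using that $\Gamma$ is nef with $\Gamma^2>0$, we obtain
\[ D\cdot\Gamma-D^2\leq e,\qquad (\Gamma-2D)\cdot\Gamma>0. \]
The inclusion $\mathcal{O}(-D)\to\mathcal{O}_Z^{\oplus2}$ is a nonzero pair of sections of $\mathcal{O}(D)$; in particular $D\cdot\Gamma\geq0$.
By the Hodge index theorem, $D^2\leq(D\cdot\Gamma)^2/\Gamma^2\leq\frac12D\cdot\Gamma$, and thus $D\cdot\Gamma\leq2e$.
Since $(D-\Gamma)\cdot\Gamma<0$, the two sections do not both vanish on $\Gamma$.
As the inclusion factors through $\mathcal{E}$, their ratio on $\Gamma$ is $h$, up to order and sign.
\end{proof}

\begin{proposition}\label{prop:degree}
Let $G$ be a finite quotient of $\Lambda$, and let $f\colon X_G\to Y$ be nonconstant.
Then
\[ \deg f\geq\frac{|G|}{4(2g+1)^2}. \]
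Equivalently, $\int_{U_G}|df|^2\,dA\geq3\alpha|G|$.
\end{proposition}
\begin{proof}
The two inequalities are equivalent because $Y$ has area $4\pi(g-1)$.

Fix $o\in U$.
The fundamental group of $\Sym^2U$ is $\Lambda$, and the embedding $U\to\Sym^2U$ given by $z\mapsto z+o$ induces the abelianization map \cite{Smith}.
Thus $U_G\to U$ extends to an \'etale $G$-cover of $\Sym^2U$, whose fundamental group is abelian.
Let $Z$ be the minimal resolution of the normalization of $\Sym^2X$ in this cover.
Then $\pi_1(Z)$ is abelian as well.
It follows that there is no dominant rational map from $Z$ to $Y$: such a map would be a morphism, and the image of $\pi_1(Z)$ would have finite index in $\pi_1(Y)$.

The curve $X+o\subset\Sym^2X$ has self-intersection one.
It meets the boundary $\bigcup_{p\in S}(X+p)$ transversally, at smooth points of the boundary.
Hence its pullback to $Z$ is a smooth curve $\Gamma\cong X_G$ with $\Gamma^2=|G|$.

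Let $h_1$ and $h_2$ be rational functions on $Y$ of degrees $2g$ and $2g+1$.
They generate $\CC(Y)$, and they satisfy an irreducible relation $R(h_1,h_2)=0$ of degree at most $2g+1$ in each variable.
Suppose that $|G|>4(2g+1)^2\deg f$.
By Lemma~\ref{lem:extension}, we can write $h_i\circ f=(u_i'/u_i)|_\Gamma$ with sections $u_i,u_i'$ of $\mathcal{O}(D_i)$, where $D_i\cdot\Gamma\leq2(2g+1)\deg f$.
Then
\[ (u_1u_2)^{2g+1}R(u_1'/u_1,u_2'/u_2) \]
is a section of $\mathcal{O}((2g+1)(D_1+D_2))$ which vanishes on $\Gamma$.
The degree of this line bundle on the nef curve $\Gamma$ is smaller than $\Gamma^2$, so the section is zero.
Therefore the functions $u_i'/u_i$ define a dominant rational map from $Z$ to $Y$, which is impossible.
\end{proof}

\section{Lower bounds for superharmonic functions}\label{sec:barrier}

In this section we prove a form of Hopf's boundary lemma for a family of large domains in $\Ut$.
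Roughly speaking, a positive superharmonic function whose Laplacian has positive density is already large at a bounded distance from every tile of the domain (Lemma~\ref{lem:barrier}(iii) and Proposition~\ref{prop:hopf}).

The shape of the domains reflects the known winding behavior on surfaces with cusps \cite{GLJ}: in time $T$, the coordinate $x$ is of size $\sqrt{T}$, whereas $y$ behaves like a Cauchy process and is of size $T$.
Throughout this section, $T$ is a sufficiently large integer.

\subsection{A barrier}

Write $\zeta\cdot\zeta=\sum_j\zeta_j^2$, and define continuous functions on $\Ut$ by
\[ \Theta=\bigl|\re\sqrt{T^2-\zeta\cdot\zeta}\,\bigr|,\qquad \varphi_T=\Theta-|x|^2-\psi-\sqrt{T}. \]
(The function $\Theta$ is modeled on the mean exit time of the Cauchy process from a ball \cite{Getoor}.)
Since $w\mapsto|\re\sqrt{w}|$ is subharmonic on $\CC$, the function $\Theta$ is subharmonic.

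For $w=T^2-\zeta\cdot\zeta$, we have $\re w=T^2-|y|^2+|\beta|^2$ and $\im w=-2y\cdot\beta$.
The identity $2\Theta^2=|w|+\re w$ gives $0\leq\Theta^2-(\re w)_+\leq|y||\beta|$.
As $\beta$ is bounded on the tiles, we obtain
\begin{equation}\label{eq:theta_tile}
\bigl|\Theta^2-(T^2-|y(\lambda)|^2)_+\bigr|\leq CT\quad\text{on }P_\lambda,\qquad\text{if }|y(\lambda)|\leq2T.
\end{equation}
Where $\Theta>0$, we also have $\Theta^2-(y\cdot\beta)^2/\Theta^2=\re w$, so that the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:theta_global}
\bigl(1-|\beta|^2/\Theta^2\bigr)\bigl(\Theta^2+|y|^2\bigr)\leq T^2.
\end{equation}

Let $L=\max_P|x|+\max_{\lambda\in\Sigma}|x(\lambda)|$.
For a constant $M$ to be chosen in the next lemma, put
\[ u_T(\lambda)=(|x(\lambda)|-L)_+^2+\sqrt{T},\qquad \Lambda_T=\{\lambda\in\Lambda : u_T(\lambda)^2+|y(\lambda)|^2\leq T^2+MT\}. \]
This is the set of lattice points of a convex body containing $0$.
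Its elements satisfy $|x(\lambda)|\leq C\sqrt{T}$ and $|y(\lambda)|\leq T+C$.

\begin{lemma}\label{lem:barrier}
For a suitable constant $M$, the following hold.
\begin{enumerate}
\item We have $\Delta\varphi_T\geq-C$ and $\varphi_T\leq T$ on $\Ut$, and $\varphi_T<0$ wherever $|\zeta|\geq T^2$.
\item If $\varphi_T$ is positive at some point of $P_\lambda$, then $\lambda+\Sigma\subset\Lambda_T$.
\item For every $\lambda\in\Lambda_{T+1}$, there is a $\mu\in\Lambda$ with $|\mu-\lambda|\leq C$ such that $\varphi_T\geq cT^{1/3}$ on $P_\mu$.
\end{enumerate}
\end{lemma}
\begin{proof}
If $\Theta>|\beta|$, then \eqref{eq:theta_global} gives $\Theta^2-|\beta|^2\leq T^2\Theta^2/(\Theta^2+|y|^2)$.
Therefore $\Theta-|\beta|\leq\min(T,T^2/|\zeta|)$ everywhere.
Together with \eqref{eq:bounded}, this proves (i).

Let $z\in P_\lambda$ satisfy $\varphi_T(z)>0$, and let $\mu\in\lambda+\Sigma$.
Then $\Theta(z)\geq u_T(\mu)\geq\sqrt{T}$ by the choice of $L$.
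Hence \eqref{eq:theta_global} gives $\Theta(z)^2+|y(z)|^2\leq T^2+CT$.
Since $|y(z)-y(\mu)|\leq C$, assertion (ii) holds if $M$ is large enough.

For (iii), put $r=|x(\lambda)|$ and $u=u_T(\lambda)$, so that
\[ \sqrt{T}\leq u\leq r^2+\sqrt{T},\qquad u^2+|y(\lambda)|^2\leq T^2+CT. \]
Choose $\lambda'$ at bounded distance from $\lambda$ with $|x(\lambda')|\leq\max(r-2L-1,C)$.
Let $\mu$ be any element of $\lambda'+\sum_{j<s}\ZZ\tau_j$.
Then $x(\mu)=x(\lambda')$, so that $|x|^2\leq(r-L)_+^2-r+C$ on $P_\mu$.
Consequently,
\begin{equation}\label{eq:steep}
\varphi_T\geq\Theta-u+r-C\quad\text{on }P_\mu.
\end{equation}

Assume first that $|y(\lambda)|\geq T/2$.
For any constant $C'$, we can choose such a $\mu$ at bounded distance from $\lambda$ with $|y(\mu)|\leq|y(\lambda)|-C'$.
If $C'$ is large enough, \eqref{eq:theta_tile} gives $\Theta^2\geq u^2+T$ on $P_\mu$, and thus $\Theta-u\geq T/(3u)$.
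By \eqref{eq:steep}, on $P_\mu$ we have
\[ \varphi_T\geq\frac{T}{3(r^2+\sqrt{T})}+r-C\geq cT^{1/3}. \]

If $|y(\lambda)|<T/2$, we take $\mu=\lambda'$.
By \eqref{eq:theta_tile}, we have $\Theta\geq T/2$ and $\Theta^2\geq u^2-CT$ on $P_\mu$, whence $\Theta\geq u-C$.
If $r\geq T^{1/3}$, the claim now follows from \eqref{eq:steep}.
Otherwise $u\leq2T^{2/3}$, and \eqref{eq:steep} gives $\varphi_T\geq T/4$ on $P_\mu$.
\end{proof}

\subsection{The boundary lemma}

Consider the union of the tiles $P_\lambda$ with $\lambda\in\Lambda_T$ and of the closed horoballs adjacent to them.
Its intersection with $\{|\zeta|\leq T^2\}$ is compact, and we let $\Omega_T$ be the interior of this intersection.
A boundary point of $\Omega_T$ either satisfies $|\zeta|=T^2$ or lies in a tile $P_\lambda$ with $\lambda\notin\Lambda_T$.
By Lemma~\ref{lem:barrier}, we thus have $\varphi_T\leq0$ on $\partial\Omega_T$.

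From now on, $Q$ denotes the kernel on $\Lambda_T$ associated with $\Omega=\Omega_T$ in Section~\ref{sec:walk}.
Let $\Phi(\lambda)$ be the positive part of the mean of $\varphi_T$ over $\partial V_\lambda$, and put $\mathcal{D}=\{\lambda:\Phi(\lambda)>0\}$.
For $\lambda\in\mathcal{D}$, Lemma~\ref{lem:barrier}(ii) shows that $\lambda\in\Lambda_T$ and $N_\lambda\subset\Omega_T$.
If moreover $|m|\leq T$, then $|\zeta|\leq CT$ on the half-disc of Lemma~\ref{lem:steps}(iii), so that this half-disc lies in $\Omega_T$.
Finally, Lemma~\ref{lem:barrier}(i) and optional stopping at $\min(\sigma,\sigma_{\Omega_T})$ give
\begin{equation}\label{eq:drift}
\Phi\leq T,\qquad Q\Phi\geq\Phi-C\quad\text{on }\mathcal{D}.
\end{equation}

\begin{proposition}\label{prop:hopf}
Let $a\colon\Lambda\to[0,A]$ be a function such that
\begin{equation}\label{eq:density}
\sum_{i=0}^{m-1}\sum_{\lambda\in\Lambda}\nu^{*i}(\lambda)\,a(\lambda)\geq\alpha m\qquad\text{for all }m\geq1.
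\end{equation}
Let $W\colon\Lambda_T\to[0,\infty)$ satisfy $W\geq QW+a$ on $\mathcal{D}$.
Then $W\geq c\,\Phi$.
Both $c$ and the required lower bound on $T$ are independent of $a$ and $W$.
\end{proposition}
\begin{proof}
For a small constant $\delta>0$, put $\mathcal{I}=\{\lambda:|x(\lambda)|^2+|y(\lambda)|\leq\delta T\}$.
By \eqref{eq:theta_tile}, we have $\Phi\geq(1-3\delta)T$ on $\mathcal{I}$.
\smallbreak

\emph{Step 1: for a suitable $\delta$, there is a constant $c_0>0$ with $W\geq c_0T$ on $\mathcal{I}$.}
Start the walk $(Z_i)$ at $\lambda\in\mathcal{I}$.
Kill it when it leaves $\mathcal{D}$ or when the underlying Brownian path leaves $\Omega_T$, and let $E_i$ be the event that it is alive after $i$ steps.
By \eqref{eq:drift}, we have $\EE[\Phi(Z_i);E_i]\geq\Phi(\lambda)-Ci$, so that $E_i$ has probability at least $1-3\delta-Ci/T$.
Let $m=\lfloor\varepsilon T\rfloor$ for a small constant $\varepsilon>0$.
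Iterating the inequality for $W$, we find
\[ W(\lambda)\geq\sum_{i<m}\EE[a(Z_i);E_i]\geq\sum_{i<m}\EE[a(Z_i)]-Cm(\delta+\varepsilon). \]
Write $\lambda=\sum_jm_j\tau_j$.
For $T\geq1/\delta$, we have $|m_j|\leq C\delta T$ if $j<s$ and $|m_j|\leq C\sqrt{\delta T}$ if $j\geq s$.
By Lemma~\ref{lem:variation}, the law of $Z_i$ is within $C\sqrt{\delta T/i}$ of $\nu^{*i}$ for $i\geq1$.
Hence \eqref{eq:density} yields
\[ W(\lambda)\geq m\bigl(\alpha-C\sqrt{\delta/\varepsilon}-C\delta-C\varepsilon\bigr)-A, \]
where $C$ does not depend on $\delta$ or $\varepsilon$.
We choose first $\varepsilon$ and then $\delta$ such that the expression in parentheses is at least $\alpha/2$.
These two constants are now fixed.
\smallbreak

\emph{Step 2: for every $\lambda\in\mathcal{D}\setminus\mathcal{I}$, we have}
\begin{equation}\label{eq:variance}
\sum_\mu Q(\lambda,\mu)\bigl(\Phi(\mu)-\Phi(\lambda)\bigr)_+^2\geq cT.
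\end{equation}
Suppose first that $|x(\lambda)|^2\geq\delta T/2$.
Since $\varphi_T$ is positive somewhere on $P_\lambda$, we have $\Theta\geq\delta T/4$ at that point.
By \eqref{eq:theta_tile}, the oscillation of $\Theta$ on the union of $P_\lambda$ and the $P_{\lambda\pm\tau_j}$ is therefore bounded.
The vectors $x(\tau_j)$ span $\RR^{2q}$, so some $\tau=\pm\tau_j$ satisfies $x(\tau)\cdot x(\lambda)\leq-c\sqrt{T}$.
Then $\Phi(\lambda+\tau)\geq\Phi(\lambda)+c\sqrt{T}$, and \eqref{eq:variance} follows from Lemma~\ref{lem:steps}(i).

Otherwise $|y(\lambda)|\geq\delta T/2$, so that $\ell=|y_j(\lambda)|\geq cT$ for some $j<s$.
For each integer $m\in[\ell/4,\ell/2]$, let $\mu=\lambda\pm m\tau_j$, with the sign that decreases $|y_j|$.
Then $x(\mu)=x(\lambda)$ and $|y(\mu)|^2\leq|y(\lambda)|^2-cT^2$.
As $|y(\lambda)|\leq T+C$, we deduce from \eqref{eq:theta_tile} that $\Phi(\mu)\geq\Phi(\lambda)+cT$.
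In particular $\mu\in\mathcal{D}$, and Lemma~\ref{lem:steps}(iii) gives $Q(\lambda,\mu)\geq c/T^2$.
Since there are at least $cT$ values of $m$, we obtain \eqref{eq:variance}.
\smallbreak

\emph{Step 3: comparison.}
Let $\lambda\in\mathcal{D}\setminus\mathcal{I}$, and let $\xi=\Phi(Z_1)-\Phi(\lambda)$ for the walk started at $\lambda$, where $\Phi(Z_1)$ is replaced by $0$ if the walk is killed.
From $e^t\geq1+t+\frac12t_+^2$, \eqref{eq:drift} and \eqref{eq:variance}, we get
\[ \EE\,e^{\kappa\xi/T}\geq1-\frac{C\kappa}{T}+\frac{c\kappa^2}{T}\geq1 \]
for a sufficiently large constant $\kappa$.
Thus the function
\[ \Psi=c_0Te^{-\kappa}\bigl(e^{\kappa\Phi/T}-1\bigr) \]
satisfies $Q\Psi\geq\Psi$ on $\mathcal{D}\setminus\mathcal{I}$.
It vanishes outside $\mathcal{D}$, and $\Psi\leq W$ on $\mathcal{I}$ by Step~1.

Suppose that $\Psi-W$ has a positive maximum on $\Lambda_T$.
Among the points where it is attained, choose $\lambda$ with $\Phi(\lambda)$ maximal.
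Then $\lambda\in\mathcal{D}\setminus\mathcal{I}$, so that $\Psi-W\leq Q(\Psi-W)$ at $\lambda$.
Hence the maximum is also attained at every $\mu$ with $Q(\lambda,\mu)>0$.
By \eqref{eq:variance}, one such $\mu$ has $\Phi(\mu)>\Phi(\lambda)$, a contradiction.
We conclude that $W\geq\Psi\geq c_0\kappa e^{-\kappa}\Phi$.
\end{proof}

\section{Rigidity}\label{sec:rigidity}

In this section we define admissible maps $\Ut\to Y$ and show that they are determined by their approximate values on a fixed compact set (Theorem~\ref{thm:rigidity}).

\subsection{Admissible maps}

Since $Y$ is allowed to degenerate, we need to keep track of its injectivity radius $\iota\colon Y\to(0,\infty)$.
Put $\rho=1+1/\sinh\iota$.
The function $\sinh\iota$ lifts to the minimum of the functions $\sinh(\ell_\gamma/2)\cosh d(\cdot,\operatorname{axis}\gamma)$, where $\gamma$ runs over the nontrivial deck transformations and $\ell_\gamma$ is the translation length.
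Hence $\log\rho$ is $1$-Lipschitz.
By the collar theorem \cite[Chapter~4]{Buser}, for small $\varepsilon$ the set $\{\iota<\varepsilon\}$ consists of at most $3g-3$ annuli, each of area at most $4\sinh\varepsilon$.
Therefore
\begin{equation}\label{eq:collar}
\int_Y\rho^{1/2}\,dA\leq C.
\end{equation}

For a holomorphic map $f\colon\Ut\to Y$ and $\lambda\in\Lambda$, we define
\[ a_f(\lambda)=\int_{P_\lambda\setminus V_\lambda}|df|^2\,dA\in[0,A],\qquad b_f(\lambda)=\sup_{P_\lambda}\,(\rho\circ f)^{1/2}|df|^2. \]

\begin{definition}\label{def:admissible}
The map $f$ is \emph{admissible} if $a_f$ satisfies \eqref{eq:density} and if $b_f(\lambda)\leq B(1+|\lambda|)^{k+1}$ for all $\lambda\in\Lambda$.
Here $B$ is a constant depending only on $U$, $g$ and the choices made above; it is fixed by the following lemma.
\end{definition}

\begin{lemma}\label{lem:many}
The constant $B$ can be chosen such that, for every finite quotient $G$ of $\Lambda$ and every nonconstant $f\colon X_G\to Y$, the translate $f\circ\lambda$ is admissible for at least $\alpha|G|/(2A)$ elements $\lambda\in G$.
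\end{lemma}
\begin{proof}
We regard $a_f$ and $b_f$ as functions on $G$.
The parts of $U$ not accounted for by $a_f$ have area less than $\alpha$.
Hence Proposition~\ref{prop:degree} gives $\sum_Ga_f\geq2\alpha|G|$.

Let $\Pi$ be the transition operator of the walk induced on $G$; it is a positive contraction of $\ell^1(G)$.
Hopf's maximal ergodic theorem \cite[Section~1.2]{Krengel} states that, for such an operator and any real function $h$, the sum of $h$ over the set $E=\{\sup_m\sum_{i<m}\Pi^ih>0\}$ is nonnegative.
For $h=\alpha-a_f$, we obtain $\sum_Ea_f\leq\alpha|G|$.
Thus $\sum_{G\setminus E}a_f\geq\alpha|G|$, and $|G\setminus E|\geq\alpha|G|/A$.
For $\lambda\notin E$, the function $a_{f\circ\lambda}$ satisfies \eqref{eq:density}.

In a local coordinate, the density of the form $|df|^2\,dA$ is subharmonic.
By the mean value inequality and the Lipschitz property of $\log\rho$, we have $b_f(\lambda)\leq C\int_{N_\lambda}(\rho\circ f)^{1/2}|df|^2\,dA$.
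Summing over $G$ and using \eqref{eq:collar}, we find $\sum_Gb_f\leq C\deg f$, and this is at most $C|G|$ because $|df|\leq1$.
Hence the function
\[ \lambda\longmapsto\sum_{\mu\in\Lambda}(1+|\mu|)^{-k-1}b_f(\lambda+\mu) \]
has mean at most $C$ on $G$.
If $B$ is large enough, it exceeds $B$ for at most $\alpha|G|/(2A)$ elements.
\end{proof}

\begin{lemma}\label{lem:depth}
If $f$ is admissible, then $\rho\circ f\leq C(1+|\lambda|)^C$ on $P_\lambda$.
\end{lemma}
\begin{proof}
The case $m=1$ of \eqref{eq:density} says that $a_f(0)\geq\alpha$.
Thus $|df|^2\geq\alpha/A$ at some point of $P$, and at this point $\rho\circ f\leq(AB/\alpha)^2$.
We can join this point to any point of $P_\lambda$ by a path of length at most $C(1+|\lambda|)$ which stays in tiles $P_\mu$ with $|\mu|\leq C(1+|\lambda|)$.
On $P_\mu$, the gradient of $(\rho\circ f)^{1/4}$ is at most $b_f(\mu)^{1/2}$.
Integrating along the path gives the claim.
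\end{proof}

\subsection{The distance between two maps}

Let $f,f'\colon\Ut\to Y$ be holomorphic, and let $\tilde f,\tilde f'\colon\DD\to\DD$ be lifts to the universal covers.
We consider the function
\[ v=\log\sinh\tfrac12d(\tilde f,\tilde f')=\log|\tilde f-\tilde f'|-\tfrac12\log(1-|\tilde f|^2)-\tfrac12\log(1-|\tilde f'|^2). \]
It does not change if both lifts are composed with the same deck transformation.
If $\tilde f\neq\tilde f'$, the second expression shows that $v$ is subharmonic, with
\begin{equation}\label{eq:laplacian}
\Delta v\geq\tfrac12|df|^2.
\end{equation}

\begin{lemma}\label{lem:propagation}
Let $R>0$.
Assume that $d(\tilde f,\tilde f')\leq1$ on a lift of $V_\mu$, and that the mean of $v$ over the boundary of this lift is at most $-m$, where $m\geq 0$.
Then $d_Y(f,f')\leq Ce^{-cm}$ at all points of $\Ut$ within distance $R$ of $V_\mu$, where $c$ and $C$ may also depend on $R$.
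\end{lemma}
\begin{proof}
Both lifts are $1$-Lipschitz.
Hence $v\leq C_1$ on a ball of bounded radius containing the $(R+1)$-neighborhood of the lift of $V_\mu$, for some constant $C_1>0$.
By Poisson's formula, $v-C_1\leq-m/2$ on the lift of $F_\mu$.
By the two-constants theorem, $v-C_1\leq-cm$ on the $R$-neighborhood.
Finally, $d_Y(f,f')\leq2e^v$.
\end{proof}

\begin{theorem}[Rigidity]\label{thm:rigidity}
There is an integer $T_0$, independent of $Y$, with the following property.
Let $f,f'\colon\Ut\to Y$ be admissible maps such that
\begin{equation}\label{eq:close}
d_Y(f,f')\leq\exp(-T^{1/4})\quad\text{on}\quad\bigcup_{\lambda\in\Lambda_T}P_\lambda
\end{equation}
holds for $T=T_0$.
Then $f=f'$.
\end{theorem}
\begin{proof}
Suppose that $f\neq f'$.
We show that, for large $T$, the inequality \eqref{eq:close} for $T$ implies \eqref{eq:close} for $T+1$.
Since $0\in\Lambda_T$ for all $T$, it then follows that $f=f'$ on $P$, which contradicts the identity theorem.

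Assume \eqref{eq:close}.
By Lemma~\ref{lem:depth}, we have $\iota\circ f\geq T^{-C}>\exp(-T^{1/4})$ on the tiles indexed by $\Lambda_T$.
Hence, on a neighborhood of the union of these tiles, each local lift of $f$ has a unique nearest local lift of $f'$.
These pairs of lifts define a single-valued function $v$ on this neighborhood.

Let $H$ be a closed horoball adjacent to one of these tiles.
Since $\Lambda_T$ is the set of lattice points of a convex body, $H$ meets the union of the tiles in a connected arc.
As $H$ is simply connected, the pair of lifts extends uniquely from this arc to $H$.
In this way $v$ extends to $\Omega_T$, where it satisfies \eqref{eq:laplacian}.
A point of $H$ with $|\zeta|\leq T^2$ has Euclidean distance at most $CT^2$ from the arc, and hence hyperbolic distance at most $C\log T$.
Since the lifts are $1$-Lipschitz, there is a constant $C_2$ such that
\[ w=C_2\log T-v \]
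is nonnegative on $\Omega_T$.
It is superharmonic, with $\Delta w\leq-\frac12|df|^2$.

For $\lambda\in\Lambda_T$, let $W(\lambda)$ be the mean of $w$ over $\partial V_\lambda$; it is finite because $f\neq f'$.
For $\lambda\in\mathcal{D}$, optional stopping and Lemma~\ref{lem:steps}(ii) give
\[ W(\lambda)\geq QW(\lambda)+\tfrac12\,\EE\int_0^{\min(\sigma,\sigma_{\Omega_T})}|df|^2(\omega_t)\,dt\geq QW(\lambda)+c\,a_f(\lambda). \]
By Proposition~\ref{prop:hopf}, applied to a constant multiple of $W$, we have $W\geq c\,\Phi$.

Now let $\lambda\in\Lambda_{T+1}$, and let $\mu$ be as in Lemma~\ref{lem:barrier}(iii).
Then $\Phi(\mu)\geq cT^{1/3}$.
In particular $\mu\in\Lambda_T$, and the mean of $v$ over $\partial V_\mu$ is at most $C_2\log T-cT^{1/3}$.
The tile $P_\lambda$ lies within a bounded distance of $V_\mu$.
Thus, by Lemma~\ref{lem:propagation},
\[ d_Y(f,f')\leq C\exp(-cT^{1/3})\leq\exp\bigl(-(T+1)^{1/4}\bigr)\quad\text{on }P_\lambda, \]
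provided that $T$ is large.
This is \eqref{eq:close} for $T+1$.
\end{proof}

\section{The proof of the de Franchis--Severi theorem for abelian towers}

We first bound the number of translates of a map.

\begin{proposition}\label{prop:index}
There is an integer $n_0$, depending only on $U$ and $g$, with the following property.
For every finite quotient $G$ of $\Lambda$, every curve $Y$ of genus $g$ and every nonconstant morphism $f\colon X_G\to Y$, the subgroup $G_f=\{\lambda\in G:f\circ\lambda=f\}$ has index at most $n_0$ in $G$.
\end{proposition}
\begin{proof}
Let $T_0$ be as in Theorem~\ref{thm:rigidity}, let $P'$ be the union of the tiles indexed by $\Lambda_{T_0}$, and put $\varepsilon=\frac14\exp(-T_0^{1/4})$.
By Lemma~\ref{lem:depth}, every admissible map sends $P'$ into a set $Y'=\{\rho\leq C\}$, on which the injectivity radius is bounded below.
Since $Y$ has area $4\pi(g-1)$, the set $Y'$ has an $\varepsilon$-net whose cardinality is bounded independently of $Y$.
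We also fix a finite $\varepsilon$-net of $P'$.

Given an admissible map, record for each point of the net of $P'$ a point of the net of $Y'$ which is within $\varepsilon$ of its image.
Two admissible maps with the same record are within $4\varepsilon$ of each other on $P'$, because they are $1$-Lipschitz.
By Theorem~\ref{thm:rigidity}, they are equal.
Thus the number of admissible maps to $Y$ is at most a constant $n_1$ which does not depend on $Y$.

Each translate of $f$ is obtained from exactly $|G_f|$ elements of $G$.
By Lemma~\ref{lem:many}, we conclude that $\alpha|G|/(2A)\leq n_1|G_f|$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The field $K_S^{\mathrm{ab}}$ is the union of the fields $\CC(X_G)$.
A subfield of genus $g$ is finitely generated, and is therefore of the form $f^*\CC(Y)$ for a nonconstant morphism $f\colon X_G\to Y$.
By Proposition~\ref{prop:index}, the map $f$ is invariant under $n_0!\,\Lambda$.
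Hence all subfields of genus $g$ are contained in $\CC(X_{G_0})$, where $G_0=\Lambda/n_0!\,\Lambda$.
The classical theorem of de Franchis--Severi for the curve $X_{G_0}$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:fermat}]
The function $(x_0/x_1)^n$ exhibits the given curve as an abelian cover of $\mathbb{P}^1$ which is unramified outside $\{0,\infty,t_1,\ldots,t_r\}$.
Thus Theorem~\ref{thm:main} applies.
\end{proof}

\subsection{Varieties of higher dimension}

In the following proof, $U$ denotes the variety in Corollary~\ref{cor:higher}.

\begin{proof}[Proof of Corollary~\ref{cor:higher}]
A rational map from a smooth variety to a projective curve of genus $g$ is a morphism.
Suppose that there is an infinite sequence of distinct subfields of genus $g$, given by nonconstant morphisms $f_i\colon U_i\to Y_i$.
We may assume that the $U_i$ form a tower of finite abelian \'etale covers of $U$, with groups $G_i$.

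Embed $U$ in a projective space, and let $\Gamma\subseteq U$ be a very general linear section of dimension one.
By the Lefschetz theorem for quasi-projective varieties \cite[Part~II, Section~5.1]{GM}, the curve $\Gamma$ is smooth and connected, and $\pi_1(\Gamma)\to\pi_1(U)$ is surjective.
Hence the preimage $\Gamma_i\subseteq U_i$ of $\Gamma$ is a connected $G_i$-cover of $\Gamma$.
As $\Gamma$ is very general, each $f_i$ is nonconstant on $\Gamma_i$, and distinct translates of $f_i$ have distinct restrictions to $\Gamma_i$.
By Proposition~\ref{prop:index}, applied to $\Gamma$ with finitely many points removed, the stabilizer of $f_i$ in $G_i$ has bounded index.

Since $\mathrm{H}_1(U,\ZZ)$ is finitely generated, all our subfields lie in the function field of a single finite cover of $U$.
This contradicts the de Franchis--Severi theorem for that variety, according to which a finitely generated extension of $\CC$ has only finitely many subfields of genus at least two \cite{HS}.
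\end{proof}

\section{Metabelian covers}\label{sec:metabelian}

In this section we show that the hypotheses of Theorem~\ref{thm:main} are needed.
The following example uses torsion points and Abhyankar's lemma in the manner of Bogomolov and Tschinkel \cite{BT}.

\begin{proposition}
Let $X$ be a curve of genus two which is a double cover of an elliptic curve $E$.
Then the \'etale Galois covers of $X$ with metabelian group dominate infinitely many pairwise non-isomorphic curves of genus two.
\end{proposition}
\begin{proof}
Take a branch point of $X\to E$ as the origin of $E$.
For $n\geq2$, let $Y_n\to E$ be a double cover branched at the origin and at a point of order $n$.
Then $Y_n$ has genus two.
A curve of genus two has finitely many involutions, and an involution with elliptic quotient determines the order of the difference of its two branch points.
Hence the $Y_n$ fall into infinitely many isomorphism classes.

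Let $Y_n'\to E$ be the Galois closure of the composition of $Y_n\to E$ with multiplication by $n$.
Its group is an extension of $E[n]$ by an elementary abelian $2$-group, and is thus metabelian.
This cover is branched only over the origin, with ramification index two.
By Abhyankar's lemma, a component of the normalization of $X\times_EY_n'$ is \'etale over $X$.
It is Galois over $X$ with metabelian group, and it dominates $Y_n$.
\end{proof}

\begin{remark}
The branch locus in Theorem~\ref{thm:main} has to be fixed, since every hyperelliptic curve is an abelian cover of $\mathbb{P}^1$.
Moreover, as observed in \cite[Section~9]{BGGP}, one cannot bound the gonality instead of the genus: each curve $y^2=1-x^n$ is dominated by a Fermat curve.
\end{remark}

\end{document}
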